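# Non-tempered Arthur packets of G₂ over all local fields of characteristic zero, and their multiplicity formula

Claude

*Autonomous unpublished manuscript*

**Abstract.** Takanashi constructed the non-tempered Arthur packets of $p$-adic $G_2$ and proved their ordinary and triality-twisted character identities. We extend this theorem to $\mathbb R$ and $\mathbb C$. We then prove that the packets satisfy Arthur's multiplicity formula over every number field, for every discrete non-tempered parameter. This settles the long-root case, which was known only for certain dihedral parameters.

## 1. Introduction

### 1.1 Parameters

Let $G=G_2$, $G'=\mathrm{PGSO}_8$, $G_0=\mathrm{SO}_8$ and $H=\mathrm{SO}_4$, all split. The pinned automorphisms of $G'$ form a symmetric group $\mathfrak S_3$. Let $\theta$ be one of order three, and put $\tilde G=G'\rtimes\theta$. *Restriction* of a representation of $G'$ means pullback to $G_0$.

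An Arthur parameter $\psi$ of $G$ gives a parameter $\psi_0$ of $G_0$ through $\hat G\subset \mathrm{Spin}_8\to \mathrm{SO}_8$. Write $[d]$ for the $d$-dimensional irreducible representation of the Arthur $\mathrm{SL}_2$, and $s_\psi$ for the image of its element $-1$. The non-tempered parameters are as follows.

| type | Arthur $\mathrm{SL}_2$ | $\psi_0$ | $A_\psi$ |
|---|---|---|---|
| (P) | principal | $[7]\oplus1$ | $1$ |
| (E) | subregular | $r_\sigma[3]\oplus\det r_\sigma\oplus 1$ | $\mathrm{Cent}_{\mathfrak S_3}(\mathrm{im}\,\sigma)$ |
| (S) | short root | $\tau[2]\oplus[3]\oplus1$ | $\{1,s_\psi\}$ |
| (L) | long root | $\tau[2]\oplus\mathrm{Sym}^2\tau\oplus1$ | $\{1,s_\psi\}$ |

Here $\sigma$ is a homomorphism from the Galois group to $\mathfrak S_3$, and $r_\sigma$ is its composite with the two-dimensional representation. In types (P) and (E), $s_\psi=1$.

Over a number field, $\tau$ is a cuspidal representation of $\mathrm{PGL}_2$. Define a character $\epsilon_\psi$ of $A_\psi$ as follows. It is trivial in types (P) and (E). In type (S), $\epsilon_\psi(s_\psi)=\varepsilon(\frac12,\tau)$. In type (L), $\epsilon_\psi(s_\psi)=\varepsilon(\frac12,\mathrm{Sym}^3\tau)$.

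Over a local field $F$, we let $\tau$ be tempered or a complementary series of exponent $<1/6$. By [BB] this includes all localizations of global parameters. If $\tau$ is a principal series, we say that $\psi$ is *of Levi type*. The component group $\mathcal S_\psi$ is trivial in that case and equals $A_\psi$ otherwise.

For $1\ne x\in A_\psi$, the endoscopic group attached to $x$ is $H$ or $\mathrm{PGL}_3$, according as $x$ has order 2 or 3. Let $\Sigma_{\psi,x}$ be its stable character attached to $\psi$. In type (E) this is a one-dimensional character. In types (S) and (L) it is the character of $\tau\circ p$, for the appropriate projection $p:H\to\mathrm{PGL}_2$.

Write $\mathrm{Tr}$ for endoscopic transfer to $G$, and $\mathcal T,\mathcal T_H$ for twisted transfer from $G,H$ to $\tilde G$. All transfers are normalized as in [T2, §1.4].

Let $\Pi_0(\psi)$ be Arthur's packet of $G_0(F)$ for $\psi_0$. Define
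$$\Pi'(\psi)=\{\pi'\in\mathrm{Irr}\,G'(F):\ \theta\pi'\cong\pi',\ \text{the restriction of }\pi'\text{ has constituents in }\Pi_0(\psi)\}.$$
We show in §3 that each such $\pi'$ is $\mathfrak S_3$-invariant. It therefore extends to $G'(F)\rtimes\mathfrak S_3$, and its *canonical twisted character* $\tilde\Theta_{\pi'}$ on $\tilde G(F)$ is independent of the extension [T2, §1.5]. For $x\in A_\psi$ with $x^2=1$, Arthur's pairing takes a common value $\langle x,\pi'\rangle$ on the constituents of the restriction, by (Q2) and Lemma 2 below. Put
$$\tilde\Theta_{\psi,x}=\sum_{\pi'\in\Pi'(\psi)}\langle xs_\psi,\pi'\rangle\,\tilde\Theta_{\pi'}.$$

### 1.2 Results

**Theorem A.** *Let $F$ be any local field of characteristic zero, and $\psi$ a parameter as above. There is a unique family of nonzero semisimple finite-length representations $\pi_\psi(\rho)$ of $G(F)$, indexed by $\rho\in\mathrm{Irr}\,\mathcal S_\psi$, such that the distributions*
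$$\Theta_{\psi,x}=\sum_\rho\mathrm{tr}\rho(xs_\psi)\,\Theta_{\pi_\psi(\rho)}\qquad(x\in A_\psi)$$
*satisfy:*

1. *$\Theta_{\psi,1}$ is stable, and $\mathcal T\Theta_{\psi,1}=\tilde\Theta_{\psi,1}$;*
2. *$\Theta_{\psi,x}=\mathrm{Tr}\,\Sigma_{\psi,x}$ for $x\neq1$.*

*Moreover:*

3. *$\tilde\Theta_{\psi,x}=\mathcal T_H\Sigma_{\psi,x}$ for $x$ of order two.*

*If $F$ is archimedean and $\psi$ is bounded on the Weil group, the $\pi_\psi(\rho)$ are unitary.*

**Theorem B.** *Let $k$ be any number field and $\psi$ a global parameter as above. Let $L^2_\psi$ be the part of $L^2_{\rm disc}(G(k)\backslash G(\mathbb A))$ whose Satake parameters are those of $\psi$ at almost all places. Then*
$$L^2_\psi\cong\bigoplus_{(\rho_v)}\dim\mathrm{Hom}_{A_\psi}\Big(\epsilon_\psi,\bigotimes_v\rho_v\Big)\cdot\bigotimes_v\pi_{\psi_v}(\rho_v),$$
*where $\rho_v\in\mathrm{Irr}\,\mathcal S_{\psi_v}$ is trivial for almost all $v$.*

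In particular, for **every** cuspidal $\tau$, the long-root near-equivalence class is
$$\bigoplus_{\prod_ve_v=\varepsilon(1/2,\,\mathrm{Sym}^3\tau)}\ \bigotimes_v\pi_v^{e_v}.$$
Here $\pi_v^+=\pi_{\psi_v}(1)$, and $\pi_v^-=\pi_{\psi_v}(\mathrm{sgn})$ is present exactly when $\tau_v$ is square-integrable. Section 7 makes this explicit for holomorphic newforms.

### 1.3 What was known and what is new

*Local results.* For $p$-adic $F$, Theorem A is Takanashi's theorem [T2, Theorem 12.3], which we use as an input. He defers the archimedean case to future work. Archimedean packets satisfying the ordinary identities were constructed in [AJ] and [ABV]. The archimedean triality identities (1) and (3), and the resulting characterization of the packets, are new.

*Global results.* For packets constructed by theta lifts, the multiplicity formula is due to Gan–Gurevich–Jiang [GGJ] and Gan [G] in type (E), and to Gan–Gurevich [GG] in type (S). Takanashi [T1] treats generic parameters coming from $\mathrm{PGL}_3$ and $\mathrm{SO}_4$.

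In type (L), the best result I know is that of Bakić–Horawa–Li-Huerta–Sweeting [BHLS, Theorem A]. It assumes that $k$ is totally real, that $\tau$ is induced from a character $\chi$ of a quadratic extension unramified above 2, that $L(\frac12,\chi)\neq0$, and a condition at infinity. Theorem B removes all these assumptions, including that $\tau$ be dihedral. In types (E) and (S) it proves the formula for the packets defined by endoscopy.

*Scope.* Like [A], [T1] and [T2], this paper rests on the stabilization of the twisted trace formula [MW], and hence on the twisted weighted fundamental lemma. For that lemma see [HD] and the introduction of [T2]. The other results assumed in [A] are supplied in [AGIKMS]. We add no further hypothesis. We do not treat generic global parameters, and we do not compare our archimedean packets with those of [ABV] in general.

*Method.* We compare the stable trace formulas of $G$ and $\tilde G$, following [A] and [T1]. The new step is Proposition 5, which computes the triality-invariant discrete spectrum of $G'$ from that of $G_0$. It uses the fact that triality fixes no nontrivial quadratic character of $G'$. One $p$-adic place then separates the endoscopic terms and yields the archimedean identities.

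## 2. Quoted results

We use the standard theorems on $\mathrm{GL}_n$ freely. In particular, a sum $\bigoplus\phi_i[d_i]$ with $\phi_i$ unitary cuspidal is determined by almost all of its Satake parameters.

**(Q1) Arthur's classification** [A, Theorems 1.5.1, 1.5.2, 2.2.1, 2.2.4, §2.4, Proposition 7.4.1]. Each member $\pi$ of the multiset $\Pi_0(\psi)$ carries a character $\langle\cdot,\pi\rangle$ of the component group $\mathcal S_{\psi_0}$. Since $1\subset\psi_0$, the members are $\mathrm O_8(F)$-invariant. If $\psi_0$ factors through a Levi subgroup, the sum of the packet is induced from the sum of the Levi packet. The packet contains the associated L-packet, compatibly with the pairings.

Globally, each discrete automorphic representation of $G_0$ belongs to the packet of a multiplicity-free sum of orthogonal parameters $\phi_i[d_i]$. If this sum $\psi_0$ contains $1$, a member $\pi$ of the global packet contributes once if $\langle\cdot,\pi\rangle$ equals Arthur's character $\epsilon_{\psi_0}$, and otherwise does not contribute.

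**(Q2) Conjugation by similitudes** [X, §3]. For an involution $x\in \mathrm{SO}_8(\mathbb C)$ centralizing $\psi_0$, let $\alpha(x)$ be the determinant of $\psi_0$ on the $(-1)$-eigenspace of $x$. Then $G'(F)$ preserves $\Pi_0(\psi)$, and
$$\langle x,\pi^g\rangle=\alpha(x)(\mathrm{sim}\,g)\,\langle x,\pi\rangle .$$
The proof is the same for all Arthur packets and all $F$: conjugation by $g$ fixes stable classes and multiplies the transfer factor attached to $x$ by $\alpha(x)(\mathrm{sim}\,g)$.

**(Q3) The Labesse–Langlands formula** [X, §5]. Let $X$ be the group of quadratic characters of $\mathbb A^\times$, viewed on $G'(\mathbb A)$ through $\mathrm{sim}$. Let $Y\subset X$ consist of those trivial on $k^\times$. Let $\pi'$ be an irreducible admissible representation of $G'(\mathbb A)$, with stabilizer $X(\pi')$ in $X$, and let $\pi$ be a constituent of its restriction. The discrete multiplicities satisfy
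$$\sum_{\omega\in X/YX(\pi')}m(\pi'\otimes\omega)=\sum_{g\in G'(\mathbb A)/G'(k)\mathrm{Stab}(\pi)}m(\pi^g).$$

**(Q4) Takanashi's theorem** [T2, §§6–12]. Theorem A holds for $p$-adic $F$. The $\pi_\psi(\rho)$ are multiplicity-free and pairwise disjoint. His packet of $G'(F)$ consists of $\mathfrak S_3$-invariant representations whose restrictions exhaust $\Pi_0(\psi)$, so it equals $\Pi'(\psi)$ by Lemma 3(a) below.

This packet has at most two members. If it has two, they are not twists of one another by a character. Indeed, in his lists exactly one is supercuspidal, or exactly one is tempered, or they are Langlands quotients for different parabolic subgroups.

**(Q5) Transfer** [MW, I.4.2, I.4.11, I.4.12, IV.3]. Transfer commutes with parabolic induction. Over archimedean fields it takes stable virtual characters to virtual characters, respects infinitesimal characters and preserves temperedness.

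Over $p$-adic fields, the space $I(\tilde G)$ of orbital integrals has a filtration with associated graded space $\bigoplus_{\tilde M}I_{\rm cusp}(\tilde M)^{W(\tilde M)}$. The same holds for the space $SI(G)$ of stable orbital integrals. Transfer identifies $I_{\rm cusp}(\tilde M)$ with the direct sum, over its elliptic endoscopic data, of the automorphism-invariant parts of the spaces $SI_{\rm cusp}$. The data used below are split and have no outer automorphisms, so their automorphisms act trivially.

## 3. Local lemmas

Let $N$ be the norm map from $\tilde G$ to $G$.

**Lemma 1.**

(a) *For a stable virtual character $S$ of $G(F)$, we have $(\mathcal TS)(\delta)=S(N\delta)$. The same holds for a standard Levi subgroup of $G$ and the corresponding $\theta$-stable Levi subgroup of $G'$.*

(b) *If $F$ is archimedean, $\mathcal T$ is injective on stable virtual characters. If $F$ is $p$-adic, $f\mapsto f^G$ maps $I(\tilde G)$ onto $SI(G)$.*

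(c) *Let $F$ be $p$-adic, $\psi$ not of Levi type, and $x\in A_\psi$ of order two. There is $f\in I(\tilde G)$ with $f^G=0$ and $\Sigma_{\psi,x}(f^H)\ne0$.*

*Proof.* (a) The endoscopic element is $\theta$ itself, so $\Delta_{\rm I},\Delta_{\rm II},\Delta_{\rm III}$ and the $\varepsilon$-factor are all 1. The Weyl discriminants satisfy $|D^{\tilde G}(\delta)|=|3|_F\,|D^G(N\delta)|$. In the Weyl integration formulas, this constant cancels the factor $|3|_F^{1/2}$ in the definition of transfer.

(b) Every maximal torus of $G$ is the coinvariant torus $T_\theta$ of a $\theta$-stable maximal torus $T$ of $G'$ [KS, Lemma 3.3.B]. The isogeny $T^\theta\to T_\theta$ has degree 3, so it is onto on real and on complex points. Thus every strongly regular element is a norm, and (a) gives injectivity.

Now let $F$ be $p$-adic. The classes of Levi subspaces $\tilde M\subset\tilde G$ and of Levi subgroups $M\subset G$ correspond bijectively, with $W(\tilde M)=W(M)$. The map $I_{\rm cusp}(\tilde M)\to SI_{\rm cusp}(M)$ is onto by (Q5), and it is $W(M)$-equivariant because its transfer factor is 1. Averaging shows that transfer is onto on each graded piece, hence onto.

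(c) The character $\Sigma_{\psi,x}$ is nonzero on regular elliptic elements near 1. It is therefore nonzero on $SI_{\rm cusp}(H)$. Apply (Q5) with $\tilde M=\tilde G$. ∎

**Lemma 2.**

(a) *$\Pi_0(\psi)$ consists of irreducible representations without repetition. In type (P) and in Levi type it is one $G'(F)$-orbit.*

(b) *Let $F=\mathbb R$, and suppose that $\mathrm{sgn}$ is not a summand of $\psi_0$. Let $\xi$ be the nontrivial character of $\mathrm{SO}(4,4)$. If $\pi$ and $\pi\otimes\xi$ both lie in $\Pi_0(\psi)$, they are $G'(\mathbb R)$-conjugate.*

*Proof.* Multiplicity one is known for $p$-adic fields [M1], for $\mathbb C$ [MR1], and for real unipotent parameters [M3]. In type (P) the packet is the trivial representation. Three cases remain.

*Levi type.* Let $\tau=\pi(\mu,\mu^{-1})$. The packet is induced from the packet of the good-parity part of $\psi_0$. This induction preserves irreducibility, by [M2, Proposition 5.1] for $p$-adic $F$ and by [MR1], [MR4] for archimedean $F$ and unitary $\mu$.

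If $F$ is archimedean and $\mu$ has exponent $0<a<1/6$, the infinitesimal character is $(a+\frac12,a-\frac12,1,0)$ or $(a+\frac12,a-\frac12,2a,0)$. No root of the nilradical is integral, so the induction is irreducible by [SpV].

The good-parity part is $[3]\oplus1$, or $1\oplus1$, or $1\oplus1\oplus\eta\oplus\eta$ with $\eta=\mu^2$ and $\eta^2=1$. Its packet is a singleton unless $\eta\neq1$, which forces $F$ to be $p$-adic. In that case the packet is the restriction of an irreducible unitary principal series of $\mathrm{GSO}_4(F)$. So there is always one orbit, which also gives (b).

For the other two cases, let $\mathcal O\subset\mathfrak{so}_8(\mathbb C)$ be the nilpotent orbit of Jordan type $(3,3,1,1)$. It has dimension 18. The associated variety of any primitive ideal with infinitesimal character $(1,1,0,0)$ contains $\mathcal O$ [BV2, Appendix].

*$F=\mathbb R$, with $\tau$ a discrete series of weight $2n$.* By [AMR], [MR2] and [MR3], the sum of the packet is $\bigoplus_{\mathfrak q}A_{\mathfrak q}(\lambda)$, in the weakly fair range. Here $\mathfrak q$ runs over the $K$-classes of parabolic subalgebras of a fixed complex type that are stable under the Cartan involution. The Levi type and the infinitesimal character, ordered according to $\mathfrak q$, are:

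- in type (L), $\mathrm{GL}_1\times\mathrm{GL}_2\times\mathrm{SO}_2$ and $(2n-1,n,n-1,0)$;
- in type (S), $\mathrm{GL}_2\times\mathrm{SO}_4$ and $(n,n-1,1,0)$.

If this vector is regular, the modules are irreducible and distinct. If it is dominant, translation to the wall shows that the nonzero ones are irreducible and distinct [KV, Chapters VII–VIII].

This leaves type (S) with $n=1$. Then $\mathfrak q$ is the Jacobson–Morozov parabolic of the even orbit $\mathcal O$, so its moment map is one-to-one over $\mathcal O$. Also $\overline{\mathcal O}$ is normal [KP]. By Vogan's criterion, a weakly fair $A_{\mathfrak q}(\lambda)$ is irreducible or zero when the moment map is birational onto a normal variety ([V]; [KV, §VIII.5]).

The associated variety of a nonzero $A_{\mathfrak q}(\lambda)$ meets $\mathcal O$ and lies in the $K_{\mathbb C}$-saturation of the nilradical of $\mathfrak q$. An element of $\mathcal O$ lies in the nilradical of only one conjugate of $\mathfrak q$. Hence the nonzero modules are distinct. This completes (a).

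For (b), type (L) is excluded because $\mathrm{sgn}\subset\mathrm{Sym}^2\tau$. In type (S) the real Levi subgroups are
$$\mathrm U(2,0)\times\mathrm{SO}(0,4),\quad \mathrm U(0,2)\times\mathrm{SO}(4,0),\quad \mathrm U(1,1)\times\mathrm{SO}(2,2).$$
The first two are connected, so twisting by $\xi$ fixes their modules. At most one other member exists, so $\pi\otimes\xi\cong\pi$.

*$F=\mathbb R$, type (E), assertion (b).* The hypothesis forces $\sigma=1$. The sum of the packet is $\mathrm{Ind}_P1$, where $P$ stabilizes an isotropic 3-space $U$. The coefficient of a real form of $\mathcal O$ in its wave front cycle is the number of real points in a fibre of the moment map [Ba].

If $e\in\mathcal O$ lies in the nilradical of $P$, then $U/\mathrm{im}\,e^2$ is an isotropic line in the quadratic plane $\ker e/\mathrm{im}\,e^2$. So a fibre has at most two points, and it has real points only if this plane is hyperbolic. In signature $(4,4)$ this determines one real orbit.

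Every constituent contributes a positive integer to the coefficient of that orbit [SV]. Hence there are at most two constituents. One of them, $\pi_1$, is spherical. The twist $\pi_1\otimes\xi$ is not in the packet, by Frobenius reciprocity, since $\xi$ is nontrivial on $K\cap P$. Thus $\pi$ and $\pi\otimes\xi$ must both be the other constituent. ∎

The characters of $G'(F)$ are the triples $(a,b,c)$ of quadratic characters of $F^\times$ with $abc=1$. The group $\mathfrak S_3$ permutes the entries, and $\omega\circ\mathrm{sim}=(1,\omega,\omega)$. We abbreviate the twist by $\omega\circ\mathrm{sim}$ to $\pi'\otimes\omega$. Two irreducible representations whose restrictions share a constituent differ by such a twist.

**Lemma 3.** *Let $\pi'\in\Pi'(\psi)$.*

(a) *Any $\theta$-invariant twist of $\pi'$ by a character is isomorphic to $\pi'$.*

(b) *$\pi'$ is $\mathfrak S_3$-invariant.*

(c) *If the restriction of $\theta(\pi'\otimes\omega)$ has constituents in $\Pi_0(\psi)$, then $\pi'\otimes\omega\cong\pi'$.*

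*Proof.* (a) If $\pi'\otimes\xi$ is invariant, then $\xi\cdot\theta\xi=\theta^2\xi$ stabilizes $\pi'$. Applying $\theta$ shows that $\xi$ does too.

(b) Let $\theta_0$ be the transposition coming from $\mathrm O_8$. By (Q1), $\theta_0\pi'$ has the same restriction as $\pi'$, so it is a twist of $\pi'$. It is $\theta$-invariant, so (a) applies.

(c) For $F=\mathbb C$ there is nothing to prove. Suppose $F=\mathbb R$ and $\mathrm{sgn}\subset\psi_0$. Apply (Q2) to the involution with $(-1)$-eigenspace $\mathrm{sgn}\oplus1$. It shows that elements of negative similitude fix no member of $\Pi_0(\psi)$. Hence $\pi'\otimes\mathrm{sgn}\cong\pi'$.

In all other cases, $\theta(\pi'\otimes\omega)=\pi'\otimes(\omega,1,\omega)$ has the same restriction as $\pi'$. For $\mathbb R$ this is Lemma 2(b). For $p$-adic $F$, it has the same restriction as some member of $\Pi'(\psi)$; that member is a twist of $\pi'$, so it equals $\pi'$ by (Q4).

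Therefore some character $(\omega,\omega_1,\omega\omega_1)$ stabilizes $\pi'$. By (b), so does $(\omega,\omega\omega_1,\omega_1)$. Their product is $(1,\omega,\omega)$. ∎

**Lemma 4.** *Theorem A holds in type (P) and in Levi type.*

*Proof.* In type (P), take the trivial representation and use Lemma 1(a).

In Levi type, $\psi$ is the parameter of a character $\chi$ of a Levi subgroup $M\cong\mathrm{GL}_2$. Let $\pi_\psi(1)$ be the semisimplification of $\mathrm{Ind}_M^G\chi$. Its character is stable, and it is unitary if $\psi$ is bounded.

By Lemma 1(a) and (Q5), its transfer is the twisted character of $\mathrm{Ind}_{M'}^{G'}(\chi\circ N)$, with the natural action of $\mathfrak S_3$. The restriction of this representation is the sum of $\Pi_0(\psi)$. By Lemmas 2(a) and 3(a), it is irreducible and is the only member of $\Pi'(\psi)$. This gives (1).

The group $M$ is also a Levi subgroup of $H$, and $\Sigma_{\psi,s_\psi}$ is induced from $\chi$. The element $s_\psi$ lies in the connected centre of $\hat M$. So the endoscopic data it induces on $M$ and on $M'\rtimes\theta$ are the principal ones, and (Q5) gives (2) and (3). Uniqueness follows from Lemma 1(b). ∎

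## 4. The triality-invariant discrete spectrum

Let $V_1,V_2,V_3$ be the 8-dimensional representations of $\mathrm{Spin}_8$, with $V_1$ standard and highest weights $\varpi_i$. The maximal torus of $\hat G$ is $\{\varpi_1=\varpi_2=\varpi_3\}$. For $\{i,j,l\}=\{1,2,3\}$, the difference $\lambda_i=\varpi_j-\varpi_l$ is a weight of $V_i$.

The Weyl group is transitive on pairs consisting of a weight of $V_1$ and a weight of $V_2$, each taken up to sign. This gives a well-known criterion:

$(*)$ *A semisimple element with eigenvalue 1 in both $V_1$ and $V_2$ is conjugate into $\hat G$.*

Semisimple classes of $\hat G$ are determined by their eigenvalues in $V_1$.

Now let $\psi$ be global, with Satake parameters $c_v\in\hat G$. Call $\psi$ *cyclic* if it has type (E) and $\mathrm{im}\,\sigma$ has order 1 or 3. If $\psi$ is not cyclic, then $\psi_0$ is a multiplicity-free sum of orthogonal parameters, and $|A_\psi|\le2$. At an unramified place, the spherical representation of $G'(k_v)$ with parameter $c_v$ lies in $\Pi'(\psi_v)$ and has trivial pairing.

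**Proposition 5.** *Suppose $\psi$ is not cyclic. Let $\pi'=\bigotimes\pi'_v$, where $\pi'_v\in\Pi'(\psi_v)$ is this spherical representation for almost all $v$. Then $m(\pi')=1$ if $\langle\cdot,\pi'\rangle=\epsilon_\psi$ on $A_\psi$, and $m(\pi')=0$ otherwise.*

*Proof.* **Step 1: component groups.** The elements of $\mathcal S_{\psi_0}$ are the even-dimensional sub-sums of $\psi_0$, up to complement. Taking determinants defines $\alpha:\mathcal S_{\psi_0}\to Y$.

We list the nonzero even-dimensional sub-sums that omit the summand 1 and have trivial determinant.

- In types (S) and (L) there is only $\tau[2]$. Indeed, a two-dimensional summand of $\mathrm{Sym}^2\tau$ has nontrivial determinant.
- If $\sigma$ is a quadratic character $\chi$, there is only $\chi[3]\oplus\chi$.
- In the other cases there is none.

Thus $\ker\alpha=A_\psi$.

In type (L), Arthur's character takes at $s_\psi$ the value
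$$\varepsilon(\tfrac12,\tau\times\mathrm{Sym}^2\tau)\,\varepsilon(\tfrac12,\tau)=\varepsilon(\tfrac12,\mathrm{Sym}^3\tau).$$
In type (S) the value is $\varepsilon(\frac12,\tau)^3$. In the other types the character is trivial. So $\epsilon_{\psi_0}|_{A_\psi}=\epsilon_\psi$.

**Step 2: counting up to twist.** Let $\pi$ be a constituent of the restriction of $\pi'$. The group $\Gamma=G'(\mathbb A)/G'(k)\mathrm{Stab}(\pi)$ is finite, with character group $Y\cap X(\pi')$. By (Q2) and Lemma 2(a), this character group contains $\mathrm{im}\,\alpha$.

Conversely, let $1\ne\eta\in Y\cap X(\pi')$. Comparing Satake parameters in $V_2$ gives $\psi_0\otimes\eta=\psi_0$. Hence $\eta$ is a summand of $\psi_0$, and $\eta=\alpha(\eta\oplus1)$.

So $\Gamma$ is dual to $\mathcal S_{\psi_0}/A_\psi$. By (Q2), as $g$ runs over $\Gamma$, the character $\langle\cdot,\pi^g\rangle$ runs once through the extensions of $\langle\cdot,\pi'\rangle$ from $A_\psi$ to $\mathcal S_{\psi_0}$. By (Q1), the right side of (Q3) is 1 if the sign condition holds, and 0 otherwise.

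Assume the sign condition, and choose $\omega\in X$ with $m(\pi'\otimes\omega)=1$. We may multiply $\omega$ by any element of $Y$. It remains to remove the twist.

**Step 3: the parameter of the triality conjugate.** The representation $\theta(\pi'\otimes\omega)$ is discrete automorphic. By (Q3), its restriction has a discrete parameter $\psi_1$. For almost all $v$,
$$c_v(\psi_1)=z_v\,c_v(\psi_0),$$
where $z_v=\pm1$ is the value of $\omega_v$ at a uniformizer. We claim that $\psi_1$ has a one-dimensional summand.

The eigenvalues of either parameter form strings $\{aq_v^{(d-1)/2},\dots,aq_v^{(1-d)/2}\}$, with $q_v^{-1/2}<|a|<q_v^{1/2}$ by the Jacquet–Shalika bound. Two such strings in the same $q_v^{\mathbb Z}$-coset are nested. The strings are therefore determined by the multiset of eigenvalues.

Let $\phi_i$ be the sum of the constituents of $\psi_i$ with $d=1$. It follows that $c_v(\phi_1)=z_vc_v(\phi_0)$. Hence $\phi_1\times\phi_1$ and $\phi_0\times\phi_0$ have the same partial L-function. The order of its pole at $s=1$ shows that $\phi_1$ and $\phi_0$ have the same number of cuspidal summands.

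Now $\phi_0$ is $1$, or $\det r_\sigma\oplus1$, or $\mathrm{Sym}^2\tau\oplus1$. The claim follows unless $\mathrm{Sym}^2\tau$ is cuspidal and $\phi_1=\tau_1\oplus\tau_2$ with each $\tau_i$ two-dimensional. In that case let $\omega_i$ be the central character of $\tau_i$. Exterior squares do not see $z_v$, so twisting them by $\omega_1^{-1}$ gives an equality of partial L-functions
$$\zeta(s)\,L(s,\omega_2\omega_1^{-1})\,L(s,\tau_1\times\tau_2\omega_1^{-1})=L(s,\mathrm{Sym}^2\tau\otimes\omega_1^{-1})^2 .$$
The left side has a pole at $s=1$, since none of its factors vanishes there. The right side is holomorphic there. This contradiction proves the claim.

**Step 4: removing the twist.** The one-dimensional summand is self-dual, so it is some $\eta\in Y$. Replace $\omega$ by $\omega\eta$. Then $1\subset\psi_1$.

Almost all Satake parameters of $\pi'\otimes\omega$ now satisfy $(*)$. So they have the same eigenvalues in $V_1$ and $V_2$, and $\psi_1=\psi_0$. By (Q1) and (Q2), the restriction of $\theta(\pi'_v\otimes\omega_v)$ has constituents in $\Pi_0(\psi_v)$ at *every* place. Lemma 3(c) gives $\pi'\otimes\omega\cong\pi'$. ∎

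## 5. The trace formulas

Fix a global $\psi$ and a sufficiently large finite set $V$ of places. For each group or twisted space $Z$ below, let $I^Z$ and $S^Z$ denote the discrete parts of its invariant and stable trace formulas. We keep only the terms that are unramified outside $V$ and whose Satake parameters map to the class of $c_v$ in $\mathrm{Spin}_8$ for all $v\notin V$.

Identities are read one archimedean infinitesimal character at a time. Once the test functions at finite places are fixed, all sums are then finite. Tensor products run over $V$, and we write $\tilde\Theta_{v,x}$ for $\tilde\Theta_{\psi_v,x}$, and so on.

The stabilization ([MW, X.8.1]; see also [A, §3.3]) gives
$$I^G=S^G+\tfrac12\mathrm{Tr}\,S^H+\tfrac13\mathrm{Tr}\,S^{\mathrm{PGL}_3},\tag{5.1}$$
$$I^{\tilde G}=\mathcal TS^G+\tfrac12\mathcal T_HS^H+\mathcal T_{\mathrm{SL}_3}S^{\mathrm{SL}_3}.\tag{5.2}$$
These data have no outer automorphisms, and $1-\theta$ is bijective on the centre of $\mathrm{Spin}_8$. So each coefficient [MW, VI.5.1] is the inverse order of the centre of the dual endoscopic group. The dual group of $\mathrm{SL}_3$ acts on $V_1$ by its adjoint representation.

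**Lemma 6.**

(a) *$I^G$ has no contribution from proper Levi subgroups.*

(b) *$S^{\mathrm{SL}_3}=0$.*

(c) *If $A_\psi$ contains an involution $s$, then $S^H=\bigotimes\Sigma_{v,s}$. Otherwise $S^H=0$.*

(d) *If $\psi$ is cyclic, with $r_\sigma=\chi\oplus\chi^{-1}$, then $S^{\mathrm{PGL}_3}$ is the sum of the distinct characters among $\chi^{\pm1}\circ\det$. Otherwise it is zero.*

*Proof.* The *exponents* of a Satake parameter are the numbers $\log_{q_v}|a|$, for its eigenvalues $a$. In types (P), (E), (S), (L), the four largest exponents of $c_v(\psi_0)$ are respectively
$$(3,2,1,0),\quad(1,1,0,0),\quad(1,\tfrac12+b,\tfrac12-b,0),\quad(\tfrac12+b,\tfrac12-b,2b,0),$$
with $0\le b<1/6$.

(a) Such a contribution would give a $\mathrm{GL}_2$-parameter $\phi$ with $\phi\oplus\phi^\vee\subset\psi_0$. The table in §1.1 excludes this.

(b) Each family of Satake parameters in the stable discrete part for $\mathrm{SL}_3$ comes from an Arthur parameter $\phi$ of $\mathrm{GL}_3$. For the terms from endoscopic tori, this uses cyclic automorphic induction.

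If $\phi$ is generic, its adjoint has exponents $(2a,a,a,0)$ with $a<1/2$. This is not in the list above. Otherwise its adjoint is $[5]\oplus[3]$, or $[3]\oplus1\oplus\mu[2]\oplus\mu^{-1}[2]$ for a character $\mu$. Neither equals $\psi_0$.

(c) The proper elliptic endoscopic groups of $H$ are tori, which contribute only zero exponents. So $S^H=I^H$.

A term of $I^H$ comes from $\mathrm{GSO}_4=(\mathrm{GL}_2\times\mathrm{GL}_2)/\mathrm{GL}_1$. It gives a pair $(\phi_a,\phi_b)$ of $\mathrm{GL}_2$-parameters with inverse central characters, up to opposite twists, such that
$$\psi_0=(\phi_a\otimes\phi_b)\oplus\mathrm{Ad}\,\phi_a\oplus1 .$$
If both are generic, all exponents are $<1/3$, which is impossible. So after twisting, one of them is $[2]$. The pair is then $(\tau,[2])$ in type (L), $([2],\tau)$ in type (S), and $(\chi[2],[2])$ if $\sigma=\chi$ has order at most 2. No pair exists in the other cases.

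None of these pairs comes from a proper Levi subgroup. By strong approximation, a discrete representation with these Satake parameters is trivial on one normal subgroup $\mathrm{SL}_2(\mathbb A)$. So it descends to $\mathrm{PGL}_2$, where multiplicity one applies.

(d) The group $\mathrm{PGL}_3$ has no proper elliptic endoscopic group. A contributing parameter $\phi$ satisfies $\phi\oplus\phi^\vee\oplus1\oplus1=\psi_0$. So $\psi$ is cyclic and $\phi=\chi^{\pm1}[3]$. ∎

**Proposition 7.** *We have*
$$I^{\tilde G}=\frac{\epsilon_\psi(s_\psi)}{|A_\psi|}\bigotimes\tilde\Theta_{v,1}+\frac12R.$$
*If $|A_\psi|$ is odd, $R=0$. If $A_\psi=\{1,s\}$, then $R=\bigotimes\tilde\Theta_{v,s}$. If $A_\psi=\mathfrak S_3$, then $R=\sum_{\pi'}e(\pi')\tilde\Theta_{\pi'}$, where $\pi'$ runs over $\prod_{v\in V}\Pi'(\psi_v)$ and $e(\pi')=\pm1$.*

*Proof.* The twisted discrete part is
$$\sum_M|W(M)|^{-1}\sum_{w}|\det(w-1\mid\mathfrak a_M)|^{-1}\,\mathrm{tr}\big(U_w\,\mathcal I_M(f)\big).$$
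Here $M$ runs over the classes of Levi subgroups of $G'$, and $w$ over the regular elements of the twisted Weyl coset of $M$. The representation $\mathcal I_M$ is induced from the discrete spectrum of $M$, and $U_w$ is the global intertwining operator at $0$.

We use the following observation. Suppose $G'(\mathbb A)\rtimes\mathfrak S_3$ acts on a space that is multiplicity-free under $G'(\mathbb A)$. Constituents not fixed by $\theta$ contribute zero to the twisted trace. An $\mathfrak S_3$-invariant constituent is preserved by $\mathfrak S_3$, so it contributes its canonical twisted character. That character is the product of the local canonical ones.

*Suppose $\psi$ is not cyclic.* A proper Levi subgroup would give a sub-sum $\phi\oplus\phi^\vee$ of $\psi_0$, so only $M=G'$ contributes. By (Q1)–(Q3), a $\theta$-invariant discrete representation with our Satake parameters has all its components in the sets $\Pi'(\psi_v)$. Proposition 5 and Lemma 3(b) give the formula.

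*Suppose $\psi$ is cyclic,* so that $\psi_0=\chi[3]\oplus\chi^{-1}[3]\oplus1\oplus1$. By (Q1), only Levi subgroups of type $A_2$ contribute, through one-dimensional representations.

These Levi subgroups form one conjugacy class. Take the representative $M$ whose roots are the six $\theta$-fixed roots. It is $\mathfrak S_3$-stable, $W(M)=\{\pm1\}$, and $\theta$ acts on the plane $\mathfrak a_M$ as a rotation of order three. The twisted coset is $\{\theta,-\theta\}$, with determinant factors $1/3$ and $1$.

An automorphic character of $M$ is given by a homomorphism $z:W_k\to Z(\hat M)$. The derived group of $\hat M$ is $\mathrm{SL}_3\subset\hat G$, and its fixed plane in $V_i$ has weights $\pm\lambda_i$. Comparing with $\psi_0$ in each $V_i$ gives $\lambda_i\circ z=1$. So $z$ takes values in the centre of $\mathrm{SL}_3$, and $z=\chi^{\pm1}$. These characters are fixed by $\mathfrak S_3$ and exchanged by $-1$.

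The representation $\mathrm{Ind}\,z_v$ is $\theta$-invariant and restricts to the sum of $\Pi_0(\psi_v)$. It is therefore multiplicity-free, and its $\theta$-invariant constituents lie in $\Pi'(\psi_v)$. Conversely, let $\pi'\in\Pi'(\psi_v)$. Some twist $\pi'\otimes\omega$ is a constituent, and then so is $\theta(\pi'\otimes\omega)$. By Lemma 3(c), $\pi'$ itself is a constituent.

By Langlands' functional equation, the operators $U_w$ for $w\in\mathfrak S_3$ define an action of $\mathfrak S_3$ on $\mathrm{Ind}\,z$. So $w=\theta$ contributes $\frac16\bigotimes\tilde\Theta_{v,1}$ for each $z$.

If $\chi\ne1$, there are two characters $z$, and $-\theta$ contributes nothing. If $\chi=1$, there is one, and $U_{-\theta}=U_{-1}U_\theta$. The involution $U_{-1}$ acts on each constituent by a sign $e(\pi')$. ∎

## 6. Proofs of Theorems A and B

### Step 1. The archimedean twisted identities

Let $F$ be archimedean. By Lemma 4, we may assume that the local parameter has type (E), or that $F=\mathbb R$ and $\tau_\infty$ is a discrete series.

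Take $k=\mathbb Q$ or $\mathbb Q(i)$, so that $k$ has one archimedean place and $k_\infty=F$. Choose a global $\psi$ with the given localization as follows.

- In types (S) and (L), take a newform of the given weight, trivial character and large prime level $u$. Then $\tau_u$ is square-integrable.
- In type (E) with $\sigma_\infty\ne1$, let $\sigma$ be the quadratic character of $\mathbb Q(i)/\mathbb Q$, and take $u=3$.
- In type (E) with $\sigma_\infty=1$, let $\sigma$ be the quadratic character of $k(\sqrt2)/k$, and take any finite place $u$.

In each case $A_\psi=\{1,s\}$. Enlarge $V$ to contain $u$. By (5.2), Lemma 6 and Proposition 7,
$$\epsilon_\psi(s_\psi)\bigotimes\tilde\Theta_{v,1}+\bigotimes\tilde\Theta_{v,s}=2\,\mathcal TS^G+\bigotimes\mathcal T_H\Sigma_{v,s}.\tag{6.1}$$

At $u$, insert the function of Lemma 1(c). The first term on each side vanishes, by (Q4) on the left. At each finite place, $\tilde\Theta_{v,s}=\mathcal T_H\Sigma_{v,s}$ is nonzero, and at $u$ it is nonzero on the chosen function. Cancelling these factors gives
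$$\tilde\Theta_{\infty,s}=\mathcal T_H\Sigma_{\infty,s}.$$
All involutions in $A_{\psi_\infty}$ are conjugate, so this proves (3).

The second terms of (6.1) now cancel for all test functions. Fix functions at the finite places with $\tilde\Theta_{v,1}(f_v)=1$. The remaining equality shows that $\tilde\Theta_{\infty,1}=\mathcal TS_\infty$ for a stable virtual character $S_\infty$ of $G(F)$. By Lemma 1(b), $S_\infty$ depends only on $\psi_\infty$.

Set $\Theta_{\infty,1}=S_\infty$, and $\Theta_{\infty,x}=\mathrm{Tr}\,\Sigma_{\infty,x}$ for $x\ne1$. Fourier inversion on $\mathcal S_{\psi_\infty}$ gives unique *virtual* representations $\pi_{\psi_\infty}(\rho)$, with complex coefficients, satisfying (1) and (2).

### Step 2. The multiplicity formula for virtual representations

Now let $k$ and $\psi$ be arbitrary. We claim that $R=\mathcal T_HS^H$ in Proposition 7. This follows from (3) and Lemma 6(c), except when $A_\psi=\mathfrak S_3$.

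In that case, choose an involution $s$, a finite place $u\in V$, and $f_u$ as in Lemma 1(c). Then $\tilde\Theta_{u,1}(f_u)=0$ and $\tilde\Theta_{u,s}(f_u)\ne0$. Hence $\Pi'(\psi_u)=\{\pi_1,\pi_2\}$, with
$$\langle s,\pi_2\rangle=-\langle s,\pi_1\rangle,\qquad\tilde\Theta_{\pi_2}(f_u)=-\tilde\Theta_{\pi_1}(f_u)\ne0.$$
Insert $f_u$ in (5.2), and use linear independence of twisted characters at the other places. For each $\pi^u\in\prod_{v\ne u}\Pi'(\psi_v)$ we obtain
$$e(\pi_1\otimes\pi^u)-e(\pi_2\otimes\pi^u)=2\langle s,\pi_1\rangle\langle s,\pi^u\rangle .$$
Since $e=\pm1$, this forces $e(\pi')=\langle s,\pi'\rangle$ for all $\pi'$. The claim follows.

Equation (5.2) and property (1) now give
$$\mathcal T\Big(S^G-\frac{\epsilon_\psi(s_\psi)}{|A_\psi|}\bigotimes\Theta_{v,1}\Big)=0.$$
By Lemma 1(b), the stable orbital integrals at the finite places can be prescribed arbitrarily, and $\mathcal T$ is injective at infinity. So the distribution in parentheses is zero.

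Substitute this into (5.1), and use Lemma 6 and property (2). The result is
$$I^G=\frac1{|A_\psi|}\sum_{x\in A_\psi}\epsilon_\psi(xs_\psi)\bigotimes\Theta_{v,x}.$$
For $A_\psi=\mathfrak S_3$, the three conjugacy classes account for the coefficients $\frac16,\frac12,\frac13$. For $A_\psi$ of order three, the two nontrivial elements correspond to $\chi^{\pm1}\circ\det$.

Orthogonality of characters now gives
$$I^G=\sum_{(\rho_v)_{v\in V}}\dim\mathrm{Hom}_{A_\psi}\Big(\epsilon_\psi,\bigotimes\rho_v\Big)\bigotimes\Theta_{\pi_{\psi_v}(\rho_v)}.\tag{6.2}$$
By Lemma 6(a), $I^G$ is the character of the part of $L^2_{\rm disc}(G)$ that is unramified with parameters $c_v$ outside $V$.

### Step 3. Positivity and unitarity

Return to the globalizations of Step 1, but take $\sigma=1$ when $\sigma_\infty=1$. Then $A_\psi$ maps isomorphically to both $\mathcal S_{\psi_\infty}$ and $\mathcal S_{\psi_u}$, and its irreducible representations are self-dual.

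Given $\rho$, choose an irreducible constituent of $\pi_{\psi_u}(\rho\otimes\epsilon_\psi)$. At every other finite place of $V$, choose one of $\pi_{\psi_v}(1)$. By (Q4), the coefficient of their tensor product in (6.2) is exactly $\Theta_{\pi_{\psi_\infty}(\rho)}$.

This coefficient is the character of a multiplicity space in $L^2_{\rm disc}(G)$. So $\pi_{\psi_\infty}(\rho)$ is a genuine unitary representation of finite length. Letting $V$ grow in (6.2) proves **Theorem B**.

### Step 4. Non-vanishing

*Type (E).* Put $d=[F:\mathbb R]$ and let $x\neq1$. The character $\Theta_{\psi,x}$ is the transfer of a one-dimensional character of an endoscopic group with two or three positive roots. It is nonzero, being positive near 1 on the regular set of the split torus. Since $G$ has six positive roots, the transfer formula shows that $\Theta_{\psi,x}(\exp tX)$ is $O(t^{-4d})$ as a distribution in $X$, as $t\to0$.

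Every irreducible representation with this infinitesimal character has Gelfand–Kirillov dimension at least $5d$ [BV2]. The leading term of an irreducible character has order $t^{-\mathrm{GKdim}}$ [BV1]. Its coefficients on nilpotent orbits are positive [SV], so leading terms cannot cancel in a genuine representation. Hence neither $\Theta_{\psi,x}$ nor $-\Theta_{\psi,x}$ is a genuine character.

For $x$ of order two, $\Theta_{\psi,x}$ is the character of $\pi_\psi(1)-\pi_\psi(\mathrm{sgn})$. So both terms are nonzero. For $x$ of order three, it is the character of $\pi_\psi(1)-\pi_\psi(r)+\pi_\psi(\mathrm{sgn})$, with $r$ two-dimensional. So $\pi_\psi(r)\ne0$.

*Types (S) and (L), with $F=\mathbb R$ and $\tau$ a discrete series.* Put $s=s_\psi$. If one $\pi_\psi(\rho)$ vanished, then $\Theta_{\psi,s}=\pm\Theta_{\psi,1}$ would be stable.

On the other $\mathrm{PGL}_2$-quotient of $H$, write the trivial representation as a principal series minus the weight-two discrete series. By (Q5) and Shelstad's identities [Sh],
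$$\Theta_{\psi,s}=\Theta_{\mathrm{Ind}_{\mathrm{GL}_2}^G(\tau|\det|^{1/2})}-\sum_{\pi\in\Pi_\phi}\langle s,\pi\rangle\Theta_\pi.\tag{6.3}$$
Here $\phi$ is the tempered parameter of $G$ coming from a discrete parameter of $H$. The induced character is stable. So stability of $\Theta_{\psi,s}$ would force $\langle s,\cdot\rangle$ to be constant on $\Pi_\phi$.

But $s$ is nontrivial in $\mathcal S_\phi$. Otherwise it would lie in a nontrivial torus centralizing $\phi$, and that torus would lie in $\hat H$, contradicting discreteness. The only other pure inner form of $G$ is compact. Thus $\Pi_\phi$ realizes all characters of $\mathcal S_\phi$ if $\phi$ is not discrete, and three of the four if it is. In both cases $\langle s,\cdot\rangle$ is not constant.

This completes the proof of **Theorem A**. ∎

## 7. Holomorphic newforms

Let $F=\mathbb R$ and let $\psi$ have type (L), with $\tau$ the discrete series of weight $2n\ge4$. Let $J$ be the Langlands quotient of the induced representation in (6.3). Let $D$ be the quaternionic discrete series with the same infinitesimal character.

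**Proposition 8.** *$\pi_\psi(1)=J$ and $\pi_\psi(\mathrm{sgn})=D$.*

*Proof.* The Adams–Johnson packet is $\{J,D\}$ [Mu, Appendix A], and the transfer $\Theta_{\psi,s}$ is a multiple of $\Theta_J+\Theta_D$ [AJ]. By (6.3) the multiple is 1. By non-vanishing, $\Theta_{\psi,1}=\kappa(\Theta_J-\Theta_D)$ with $\kappa=\pm1$.

Put $\tau_1=\tau|\det|^{1/2}$. By (6.3), $\Theta_{\psi,1}-\kappa\,\Theta_{\mathrm{Ind}\,\tau_1}$ is stable and tempered.

The corresponding Levi subgroup of $G'$ is $(\mathrm{GL}_2^3\times\mathrm{GL}_1)/\mathrm{GL}_1^3$. By Lemma 1(a), $\tau_1$ transfers to the twisted character of $\tau_1^{\boxtimes3}\boxtimes\omega_{\tau_1}^{-1}$, with $\mathfrak S_3$ permuting the factors. Let $J'$ be the Langlands quotient of the representation induced from it. By (Q5), $\tilde\Theta_{J'}$ has coefficient $\kappa$ in $\mathcal T\Theta_{\psi,1}$. Hence $\kappa=\langle s,J'\rangle$.

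The restriction of $J'$ lies in the L-packet associated with $\psi_0$, and $s=s_\psi$ is trivial in the component group of that L-parameter. So $\kappa=1$ by (Q1). ∎

Combining this with Theorem B gives the following.

**Corollary C.** *Let $\tau$ come from any holomorphic newform over $\mathbb Q$ of weight $2n\ge4$ and trivial character. Let $\psi$ be its long-root parameter, and put $\pi_f=\bigotimes_p\pi_{\psi_p}(1)$. Exactly one representation with finite part $\pi_f$ occurs in $L^2_{\rm disc}(G_2)$, and it occurs once. Its archimedean component is $J$ if $\varepsilon(\frac12,\mathrm{Sym}^3\tau)=1$, and the quaternionic discrete series $D$ if $\varepsilon(\frac12,\mathrm{Sym}^3\tau)=-1$.*
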